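\documentclass[reqno,english]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}
\usepackage[noadjust]{cite}
\usepackage[letterpaper]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{observation*}{Observation}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fC}{\mathfrak C}

\begin{document}

\title{Disjoint fillings and complete minors in simplicial complexes}
\author{Claude}
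\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a simplicial complex has more than $C_d\,t^{d+1}$ times as many $d$-faces as $(d-1)$-faces, then it contains the complete $d$-complex on $t$ vertices as a homological minor, over every field. This extends Mader's theorem on graph minors to all dimensions and confirms a conjecture of Wagner, who had established it for random complexes. For $d=2$, any $27t^3n^2$ triangles on $n$ vertices contain such a minor, where the previous bound had order $n^{8/3}$. We deduce a bound on the size of the smallest minor, and show that the van Kampen--Flores and topological Tverberg theorems hold for every complex whose average degree exceeds a constant.
\end{abstract}

\maketitle

\section{Introduction}
How many triangles on $n$ vertices does it take before one can draw a complete graph $K_t$ and fill all of its $\binom t3$ triangular cycles at once, so that disjoint cycles receive vertex-disjoint fillings? The answer depends on what counts as a filling. Benjamini, Lubetzky and Peled~\cite{BLP} compared disks, null-homotopies and homological fillings of a single cycle under random weights, and found that with high probability the three have the same minimum weight. Once triangles are simply present or absent, the notions separate. Disks cannot be guaranteed by $o(n^{5/2})$ triangles~\cite{BES}, whereas Wagner~\cite{Wagner11} showed that $Cn^2$ \emph{random} triangles already carry disjoint homological fillings. He conjectured that randomness is not needed, and that in every dimension a large constant average degree suffices (see~\cite{Wagner11,Wagner13}). For graphs this is the classical theorem of Mader~\cite{Mader} on complete minors.

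We prove this conjecture in all dimensions and over all fields, with a constant that is polynomial in~$t$. Counting dimensions shows at once that such a complex has many cycles, but it says nothing about the vertices that they use, and at this density a single filling may have to visit a constant proportion of all vertices. Our main step finds, in the link of a vertex, a large \emph{linear space} of cycles, each of which can be filled using only its own vertices and those of a sparse set reserved in advance.

\subsection{Setup and main results}\label{subsec:main}
Fix a field $\F$, and let $X$ be a simplicial complex on a finite ordered vertex set $V$. We write $f_j(X)$ for the number of its $j$-dimensional faces and $X[A]$ for the subcomplex induced on $A\subseteq V$. Chains are viewed as elements of the exterior algebra of $\F^V$: the face $\sigma=\{v_0<\dots<v_j\}$ corresponds to $e_\sigma=e_{v_0}\wedge\dots\wedge e_{v_j}$, and $\fC_j(X)$ is spanned by the $j$-faces. In particular, $e_\emptyset=1$ spans $\fC_{-1}(X)=\F$. The boundary operator $\partial e_\sigma=\sum_i(-1)^ie_{\sigma\setminus\{v_i\}}$ satisfies
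\begin{equation}\label{eq:cone}
\partial(e_v\wedge z)=z-e_v\wedge\partial z\,.
\end{equation}
A chain $z$ is a \emph{cycle} if $\partial z=0$, and $y$ is a \emph{filling} of $z$ if $\partial y=z$. The union of the faces in the support of $z$ is denoted by $V(z)$.

Let $K_t^d$ be the complex of all subsets of $[t]=\{1,\dots,t\}$ with at most $d+1$ elements.

\begin{definition*}
A \emph{$K_t^d$-minor} of $X$ over $\F$ consists of pairwise disjoint \emph{branch sets} $V_1,\dots,V_t\subseteq V$ and chains
\[
z_S\in\fC_{|S|-1}\Big(X\Big[\bigcup_{i\in S}V_i\Big]\Big)\qquad(S\subseteq[t],\ |S|\le d+1)\,,
\]
such that $z_\emptyset=1$ and, for every nonempty $S=\{s_0<\dots<s_j\}$, the chain $z_S$ is a filling of
\begin{equation}\label{eq:bS}
b_S:=\sum_{i=0}^j(-1)^i z_{S\setminus\{s_i\}}\,.
\end{equation}
Formula~\eqref{eq:bS} also makes sense for $|S|=d+2$, and we call the resulting $d$-cycles $b_S$ the \emph{top cycles} of the minor.
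\end{definition*}

Thus $e_S\mapsto z_S$ is a chain map that preserves the augmentation and sends disjoint faces to vertex-disjoint chains. Over $\F_2$, the existence of such a map is Wagner's definition of a homological minor. The map restricts to any subcomplex of $K_t^d$, so complete complexes are the only ones that need to be considered.

\begin{maintheorem}\label{mainthm:minor}
Let $d,t\ge1$, let $\F$ be a field, and set $C_d=2\cdot3^{d(d+1)/2}$. Every finite simplicial complex $X$ with
\begin{equation}\label{eq:main}
f_d(X)>C_d\,t^{d+1}f_{d-1}(X)
\end{equation}
has a $K_t^d$-minor over $\F$.
\end{maintheorem}

For $t\ge d+2$ a minor contains a nonzero $d$-cycle (see the observation below), whereas the $\binom{n-1}d$ faces through one vertex contain none. Hence, for fixed $t\ge d+2$, the maximum number of $d$-faces in an $n$-vertex complex with no $K_t^d$-minor is $\Theta(n^d)$. In the language of~\cite{BLP}, however the $\binom n3$ triangles are weighted, the $27t^3n^2$ lightest ones carry a $K_t^2$-minor. We do not know the optimal dependence on $t$ in~\eqref{eq:main}; the complex $K_{t-1}^d$ shows that it is at least linear.

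In denser complexes the minor can be taken to be small.

\begin{maintheorem}\label{mainthm:small}
For all $d,t\ge1$ there is $B=B(d,t)$ with the following property. If $B/n\le\theta\le1$ and $X$ is an $n$-vertex complex with $f_d(X)\ge\theta\binom n{d+1}$, then over any field $X$ has a $K_t^d$-minor whose chains use at most $B/\theta$ vertices and at most $B(B/\theta)^d$ faces of dimension $d$.
\end{maintheorem}

In particular, any $n^{2+\alpha}$ triangles contain a $K_t^2$-minor with $O(n^{2-2\alpha})$ triangles. For $0<\alpha<\frac12$ and $t\ge4$ this exponent is best possible over $\F_2$. Indeed, Dotterrer, Guth and Kahle~\cite{DGK} showed that for every $\epsilon>0$ there are such complexes in which each nonzero $2$-cycle has $\Omega(n^{2-2\alpha-\epsilon})$ triangles.

Minors also transfer intersection theorems from complete complexes to sparse ones.

\begin{maintheorem}\label{mainthm:tverberg}
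Let $r\ge2$ be a prime power, let $d,m\ge1$ satisfy $(r-1)m\le rd$, and put $t=(d+1)(2r-1)$. If $X$ satisfies~\eqref{eq:main}, then for every continuous map $F:|X|\to\R^m$ there are $r$ pairwise disjoint faces of $X$ whose images have a common point.
\end{maintheorem}

The condition $(r-1)m\le rd$ is necessary for $d$-dimensional $X$, as generic affine maps show. The case $r=2$, $m=2d$ is a sparse van Kampen--Flores theorem: a complex that embeds topologically in $\R^{2d}$ has $f_d=O(f_{d-1})$. The case $m=d$ is a sparse topological Tverberg theorem, and there $r$ may be any integer after rounding it up to a power of two.

We end this part by checking that a minor cannot be degenerate.

\begin{observation*}
The chain map $e_S\mapsto z_S$ of a $K_t^d$-minor is injective. In particular, its top cycles are nonzero.
\end{observation*}

Indeed, consider the simplicial map that sends all of $V_i$ to $i$. It takes $z_S$ to a multiple of $e_S$. By induction on $|S|$, the boundary of this multiple is $\partial e_S\neq0$, so the multiple is $e_S$ itself.

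\subsection{Related work}\label{subsec:related}
The problem lies between three lines of research, which we now describe along with the ideas borrowed from them.

\subsubsection*{Fillings in random complexes}
In the complex $Y_2(n,p)$ of Linial and Meshulam~\cite{LM}, all cycles acquire $\F_2$-fillings at $p\sim2\log n/n$. Null-homotopies require $p=n^{-1/2+o(1)}$, by a theorem of Babson, Hoffman and Kahle~\cite{BHK}, and the sharp threshold for all triangles to bound disks is due to Luria and Peled~\cite{LP}. The weighted version of these questions is the subject of~\cite{BLP}. The same gap appears when many cycles are to be filled disjointly. Gundert and Wagner~\cite{GW} located the threshold for a homeomorphic copy of $K_t^2$ at order $n^{-1/2}$, while Wagner~\cite{Wagner11} proved that $Y_d(n,C/n)$ has $K_t^d$ as a homological minor with high probability once $C=C(d,t)$ is large. This is the closest predecessor of Theorem~\ref{mainthm:minor}. Its proof relies on the expansion of the random complex, whereas here nothing is assumed beyond two face numbers.

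\subsubsection*{Minors and homeomorphs in arbitrary complexes}
Mader~\cite{Mader} proved that a large constant average degree forces a $K_t$-minor in a graph, and the order $t\sqrt{\log t}$ of that constant was found by Kostochka~\cite{Kostochka} and Thomason~\cite{Thomason}. For $d\ge2$, the best general bounds that we know of came from finding a homeomorphic copy of $K_t^d$. These are $O(n^{8/3})$ triangles for $d=2$, due to Sankar~\cite{Sankar} after work of Keevash, Long, Narayanan and Scott~\cite{KLNS}, and $O(n^{d+1-\lambda_d})$ faces with $\lambda_d=d^{-2d^2}$ in general, due to Long, Narayanan and Yap~\cite{LNY}. That route cannot reach $O(n^d)$, by the lower bound of Brown, Erd\H{o}s and S\'os~\cite{BES}, and conversely our results say nothing about homeomorphic copies.

Two of our ingredients come from this literature. As in~\cite{KLNS,Sankar}, the skeleton of the minor is placed in a vertex link, and its cycles are then filled away from that vertex. As in the work of Kupavskii, Polyanskii, Tomon and Zakharov~\cite{KPTZ}, the fillings are confined to random vertex sets, and failures are counted by applying a deterministic bound inside the random set. What is new is the linear space of Lemma~\ref{lem:local}, together with the induction over linear constraints that it makes possible.

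\subsubsection*{Embeddability and Tverberg-type theorems}
The question of whether $f_d=O(f_{d-1})$ for complexes in $\R^{2d}$ goes back to Gr\"unbaum~\cite{Grunbaum}, and was the motivation for Wagner's conjecture. Forbidden subcomplexes give $O(n^{d+1-3^{1-d}})$ faces~\cite{Parsa}, and Adiprasito~\cite{Adiprasito} obtained the bound $f_d\le(d+2)f_{d-1}$ for piecewise linear embeddings from his Lefschetz theorem. The case $r=2$ of Theorem~\ref{mainthm:tverberg} has a much worse constant, but it needs only linear algebra and the Borsuk--Ulam theorem. For complete and complete multipartite complexes, the conclusion of Theorem~\ref{mainthm:tverberg} is classical~\cite{BSS,Sarkaria,Volovikov,ZV}, and Wagner~\cite{Wagner11} treated random complexes. Excluded homological minors also underlie topological Helly theorems; see~\cite{GPPTW,ABG}.

\subsection*{Organization}
Section~\ref{sec:constraints} establishes a stronger form of Theorem~\ref{mainthm:minor}, in which the top cycles must satisfy given linear equations, and derives Theorems~\ref{mainthm:minor} and~\ref{mainthm:small} from it. Theorem~\ref{mainthm:tverberg} is proved in Section~\ref{sec:maps}.

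\section{Minors under linear constraints}\label{sec:constraints}

The field $\F$ and the integer $t$ are fixed in this section, and we set
\[
q=\frac1{2t}\,.
\]
A \emph{$k$-graph} on $V$ is a family $H\subseteq\binom Vk$, whose members we call faces. Let $\fC(H)$ be the span of $\{e_\sigma:\sigma\in H\}$, and let $H[A]$ be the family of faces contained in $A$. A minor of $H$ means a minor of the $(k-1)$-dimensional complex that $H$ generates.

A \emph{constraint} on $H$ is a pair $(\varphi,\rho)$, where $\varphi$ is a linear functional on $\fC(H)$ and $\rho\subseteq V$ is a set of at most $k$ vertices, called the \emph{anchor}, such that
\[
\varphi(e_\sigma)=0\qquad\mbox{for every $\sigma\in H$ with $\rho\not\subseteq\sigma$}\,.
\]
Any functional may be anchored at $\emptyset$, but larger anchors will be cheaper. A \emph{system} is a finite list $\Phi$ of constraints. Its solution space and its \emph{cost} are
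\begin{equation}\label{eq:cost}
Z(\Phi)=\bigcap_{(\varphi,\rho)\in\Phi}\ker\varphi\,,\qquad\|\Phi\|=\sum_{(\varphi,\rho)\in\Phi}q^{|\rho|-k}\,.
\end{equation}
The system is \emph{closed} if every element of $Z(\Phi)$ is a cycle. The statement that we prove by induction is as follows.

\begin{theorem}\label{thm:constrained}
Let $k\ge1$ and let $\Phi$ be a closed system on a $k$-graph $H$. If
\[
|H|>M_k\|\Phi\|\qquad\mbox{for}\qquad M_k=3^{\binom k2}t^{k-1}\,,
\]
then $H$ has a $K_t^{k-1}$-minor all of whose top cycles belong to $Z(\Phi)$.
\end{theorem}

Until~\S\ref{subsec:proofs} we fix $k\ge2$, a $k$-graph $H$ and a closed system $\Phi$ on it, and abbreviate
\[
Z=Z(\Phi)\,,\qquad Z[A]=Z\cap\fC(H[A])\quad(A\subseteq V)\,.
\]

\subsection{Defects of stars}
For $\pi\subseteq V$, let $P_\pi$ be the coordinate projection of $\fC(H)$ onto the faces that contain $\pi$. For $\pi\subseteq A\subseteq V$, define the \emph{defect}
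\begin{equation}\label{eq:defect}
\delta(\pi,A)=\dim P_\pi\fC(H[A])-\dim P_\pi Z[A]\,.
\end{equation}
This is the number of linear conditions that a chain on the star of $\pi$ in $H[A]$ has to meet in order to extend to a solution supported in $A$. The following bound is a linear form of Shearer's inequality~\cite{CGFS}.

\begin{claim}\label{clm:shearer}
Let $A\subseteq V$, and let $N(A)$ be the number of constraints of $\Phi$ whose anchor is contained in $A$. For every $1\le j\le k$,
\[
\sum_{\pi\in\binom Aj}\delta(\pi,A)\le\binom kjN(A)\,.
\]
\end{claim}

\begin{proof}
A constraint whose anchor is not contained in $A$ vanishes on $\fC(H[A])$. So $Z[A]$ has codimension at most $N(A)$ in $\fC(H[A])$, and there is a family $D\subseteq H[A]$ of at most $N(A)$ faces with $\fC(H[A])=Z[A]+\fC(D)$. Applying $P_\pi$ to this equality gives
\[
\delta(\pi,A)\le\dim P_\pi\fC(D)=|\{\sigma\in D:\pi\subseteq\sigma\}|\,.
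\]
Each face of $D$ is counted for exactly $\binom kj$ sets $\pi$ of size $j$.
\end{proof}

\begin{corollary}\label{cor:sampling}
Let $U$ contain each vertex of $V$ independently with probability $q$. For every $1\le j\le k$,
\[
\sum_{\pi\in\binom Vj}q^{j-k}\,\E\,\delta(\pi,U\cup\pi)\le\binom kj\|\Phi\|\,.
\]
\end{corollary}

\begin{proof}
The variable $\delta(\pi,U\cup\pi)$ is a function of $U\setminus\pi$, so it is independent of the event $\pi\subseteq U$. On that event it equals $\delta(\pi,U)$. Together with Claim~\ref{clm:shearer}, this gives
\[
\sum_{\pi\in\binom Vj}q^j\,\E\,\delta(\pi,U\cup\pi)=\E\sum_{\pi\in\binom Uj}\delta(\pi,U)\le\binom kj\E N(U)\,.
\]
Finally, $\E N(U)=\sum_{(\varphi,\rho)\in\Phi}q^{|\rho|}=q^k\|\Phi\|$.
\end{proof}

\subsection{Filling a cycle on its own vertices}
For $T\subseteq V$ and $o\in T$, the link of $o$ in $H[T]$ is the $(k-1)$-graph
\[
L(o,T)=\big\{\tau\subseteq T\setminus\{o\}\,:\;\tau\cup\{o\}\in H\big\}
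\]
on the vertex set $T\setminus\{o\}$. A cycle $z$ in this link is filled by the cone $e_o\wedge z$, but all of these fillings meet at~$o$. We would like to fill $z$ within $V(z)\cup U$ instead, for a reserved set $U$. The cycles that admit such a filling need not form a linear space, since a vertex can cancel in the sum of two cycles and survive in the sum of their fillings. The next lemma, which is the heart of the proof, shows that they contain a linear space whose equations are controlled by the defects.

\begin{lemma}\label{lem:local}
Let $T,U\subseteq V$ be disjoint, let $o\in T$, and put
\[
L=L(o,T)\,,\qquad\Pi=\{\pi\subseteq T\,:\;o\in\pi,\ |\pi|\le k\}\,.
\]
There is a system $\Psi$ on $L$, consisting of $\delta(\pi,U\cup\pi)$ constraints anchored at $\pi\setminus\{o\}$ for each $\pi\in\Pi$, with the following property. For every $z\in Z(\Psi)$ there is a chain $y$ such that
\begin{equation}\label{eq:local}
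y\in\fC\big(H[V(z)\cup U]\big)\,,\qquad\partial y=z\,,\qquad e_o\wedge z-y\in Z\,.
\end{equation}
In particular, $\Psi$ is closed.
\end{lemma}

\begin{proof}
We build an element of $Z$ that agrees with $e_o\wedge z$ on all faces through $o$, treating these faces in decreasing order of their intersection with $T$.

For $\pi\in\Pi$, let $Q_\pi$ be the coordinate projection of $\fC(H[T\cup U])$ onto the faces $\sigma$ with $\sigma\cap T=\pi$. These are precisely the faces of $H[U\cup\pi]$ that contain $\pi$. Hence $Q_\pi$ agrees with $P_\pi$ on $\fC(H[U\cup\pi])$, and by~\eqref{eq:defect},
\[
I_\pi:=Q_\pi Z[U\cup\pi]\qquad\mbox{has codimension $\delta(\pi,U\cup\pi)$ in}\qquad J_\pi:=Q_\pi\fC(H[T\cup U])\,.
\]
Note also that for $\pi,\pi'\in\Pi$,
\begin{equation}\label{eq:triangular}
Q_\pi\mbox{ vanishes on }\fC(H[U\cup\pi'])\mbox{ unless }\pi\subseteq\pi'\,.
\end{equation}
Choose a linear right inverse of the surjection $Q_\pi:Z[U\cup\pi]\to I_\pi$, and extend it linearly to $J_\pi$ in any way. This gives a linear map
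\begin{equation}\label{eq:R}
R_\pi:J_\pi\to Z[U\cup\pi]\qquad\mbox{with}\qquad Q_\pi R_\pi x=x\quad\mbox{for all }x\in I_\pi\,.
\end{equation}
Define linear maps $g_\pi:\fC(L)\to J_\pi$, by downward induction on $|\pi|$, through
\begin{equation}\label{eq:g}
g_\pi(z)=Q_\pi\Big(e_o\wedge z-\sum_{\pi'\in\Pi\,:\;\pi'\supsetneq\pi}R_{\pi'}g_{\pi'}(z)\Big)\,.
\end{equation}

We claim that for every $z\in\fC(L)$,
\begin{equation}\label{eq:support}
g_\pi(z)=0\quad\mbox{unless $\pi\setminus\{o\}$ is contained in a face in the support of $z$}\,.
\end{equation}
Suppose that no such face contains $\pi\setminus\{o\}$. Then $Q_\pi(e_o\wedge z)=0$. Moreover, no such face contains $\pi'\setminus\{o\}$ for any $\pi'\supsetneq\pi$, so by downward induction the sum in~\eqref{eq:g} vanishes as well. This proves~\eqref{eq:support}.

For each $\pi\in\Pi$, take $\delta(\pi,U\cup\pi)$ functionals on $J_\pi$ whose common kernel is $I_\pi$, and compose them with $g_\pi$. By~\eqref{eq:support}, the resulting functionals vanish on $e_\tau$ unless $\pi\setminus\{o\}\subseteq\tau$, so they are constraints on $L$ anchored at $\pi\setminus\{o\}$. Let $\Psi$ be the list of all these constraints. Then
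\[
Z(\Psi)=\{z\in\fC(L)\,:\;g_\pi(z)\in I_\pi\mbox{ for all }\pi\in\Pi\}\,.
\]

Given $z\in Z(\Psi)$, set
\[
\zeta=\sum_{\pi\in\Pi}R_\pi g_\pi(z)\in Z\,,\qquad y=e_o\wedge z-\zeta\,.
\]
For each $\pi\in\Pi$, we use~\eqref{eq:triangular} and~\eqref{eq:R}, and then~\eqref{eq:g}, to get
\[
Q_\pi\zeta=g_\pi(z)+Q_\pi\sum_{\pi'\supsetneq\pi}R_{\pi'}g_{\pi'}(z)=Q_\pi(e_o\wedge z)\,.
\]
Every face of $H[T\cup U]$ through $o$ meets $T$ in a member of $\Pi$, and therefore $o\notin V(y)$. By~\eqref{eq:support}, only sets $\pi\subseteq V(z)\cup\{o\}$ contribute to $\zeta$, and the contribution of $\pi$ is supported in $U\cup\pi$. Thus $V(y)\subseteq V(z)\cup U$.

It remains to compute $\partial y$. As $\Phi$ is closed, $\partial\zeta=0$, and~\eqref{eq:cone} gives $\partial y=z-e_o\wedge\partial z$. Neither $\partial y$ nor $z$ involves the vertex $o$, whereas every face of $e_o\wedge\partial z$ does. So the last term vanishes and $\partial y=z$.
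\end{proof}

\subsection{Choosing a link}
We now apply Lemma~\ref{lem:local} with $t$ disjoint reserved sets. A first moment computation shows that some link is large enough to pay for all the resulting constraints.

\begin{lemma}\label{lem:link}
Let $M>0$ and suppose that $|H|>3^{k-1}tM\|\Phi\|$. Then there are a partition $V=T\cup U_1\cup\dots\cup U_t$, a vertex $o\in T$, and a closed system $\Psi$ on $L=L(o,T)$, such that the following hold.
\begin{enumerate}[(i)]
\item $|L|>M\|\Psi\|$.
\item For every $z\in Z(\Psi)$ and every $i\in[t]$, some chain $y$ satisfies~\eqref{eq:local} with $U=U_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Place each vertex, independently, in $T$ with probability $\frac12$ and in each of $U_1,\dots,U_t$ with probability~$q$. For $o\in T$, let $\Psi_o$ be the concatenation of the $t$ systems that Lemma~\ref{lem:local} provides for $U=U_1,\dots,U_t$. This system is closed and satisfies~(ii), so we only need to find an outcome and a vertex $o$ for which (i) holds.

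A face of $H$ lies in $T$ with probability $2^{-k}$, in which case it contributes to $k$ links. Hence
\begin{equation}\label{eq:faces}
\E\sum_{o\in T}|L(o,T)|=k2^{-k}|H|\,.
\end{equation}
If $|\pi|=j$ and $o\in\pi$, then a constraint on a $(k-1)$-graph anchored at $\pi\setminus\{o\}$ costs $q^{(j-1)-(k-1)}=q^{j-k}$. There are $j$ choices of $o$ in $\pi$, and so
\[
\sum_{o\in T}\|\Psi_o\|=\sum_{i=1}^t\sum_{j=1}^k\sum_{\pi\in\binom Vj}\one\{\pi\subseteq T\}\;j\,q^{j-k}\,\delta(\pi,U_i\cup\pi)\,.
\]
The event $\pi\subseteq T$ has probability $2^{-j}$. It is independent of $\delta(\pi,U_i\cup\pi)$, which depends only on the placement of the vertices outside $\pi$. By Corollary~\ref{cor:sampling},
\begin{equation}\label{eq:costs}
\E\sum_{o\in T}\|\Psi_o\|\le t\,\|\Phi\|\sum_{j=1}^kj\binom kj2^{-j}=k2^{-k}\,3^{k-1}t\,\|\Phi\|\,.
\end{equation}
Combining~\eqref{eq:faces} and~\eqref{eq:costs},
\[
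\E\sum_{o\in T}\big(|L(o,T)|-M\|\Psi_o\|\big)\ge k2^{-k}\big(|H|-3^{k-1}tM\|\Phi\|\big)>0\,.
\]
Therefore one of the summands is positive for some outcome.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:constrained} and the main results on minors}\label{subsec:proofs}
The apex $o$ appears in none of the new fillings, and it also cancels from the top cycles. This cancellation is what lets the induction continue.

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:constrained}}}]
We use induction on $k$. The case $k=1$ is the familiar greedy proof of Tverberg's theorem for affine hulls. Here $H$ is a set of vertices. Suppose that $n_0$ constraints are anchored at $\emptyset$ and $n_1$ at single vertices, so that $|H|>2tn_0+n_1$. After discarding the anchors of the latter, we are left with a set $H'$ of more than $2tn_0$ vertices, on which only the first $n_0$ constraints can be nonzero. Evaluating them assigns a vector $a_v\in\F^{n_0}$ to each $v\in H'$.

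For $i=1,\dots,t$ in turn, remove from $H'$ a set $V_i$ of at most $n_0$ vertices whose vectors span the vectors of all vertices not yet removed. Some vertex $o$ survives all $t$ rounds. For each $i$, the vector $a_o$ is then spanned by those of $V_i$, which means that $e_o-z_{\{i\}}\in Z(\Phi)$ for some chain $z_{\{i\}}$ supported on $V_i$. As $\Phi$ is closed, $\partial z_{\{i\}}=\partial e_o=1$. These chains form a $K_t^0$-minor, and its top cycles $z_{\{j\}}-z_{\{i\}}$ lie in $Z(\Phi)$.

Now let $k\ge2$. Since $M_k=3^{k-1}tM_{k-1}$, Lemma~\ref{lem:link} applies with $M=M_{k-1}$. Let $T,U_1,\dots,U_t$, $o$, $L$ and $\Psi$ be as given there. By the induction hypothesis, $L$ has a $K_t^{k-2}$-minor, with branch sets $V_1',\dots,V_t'\subseteq T\setminus\{o\}$ and chains $(z_S)_{|S|\le k-1}$, such that
\[
b_S\in Z(\Psi)\qquad\mbox{for every }S\in\tbinom{[t]}k\,.
\]
Set $V_i=V_i'\cup U_i$; these sets are pairwise disjoint. For each $S$ of size $k$, apply Part~(ii) of Lemma~\ref{lem:link} with $z=b_S$ and $i=\max S$, and let $z_S$ be the resulting chain. By~\eqref{eq:local}, we have $z_S\in\fC(H)$ and
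\[
\partial z_S=b_S\,,\qquad V(z_S)\subseteq V(b_S)\cup U_{\max S}\subseteq\bigcup_{i\in S}V_i\,.
\]
So the chains $(z_S)_{|S|\le k}$ form a $K_t^{k-1}$-minor of $H$ with branch sets $V_1,\dots,V_t$.

Finally, let $S=\{s_0<\dots<s_k\}$ have $k+1$ elements. By the last part of~\eqref{eq:local}, modulo $Z(\Phi)$ we have
\[
b_S=\sum_{i=0}^k(-1)^iz_{S\setminus\{s_i\}}\equiv e_o\wedge\sum_{i=0}^k(-1)^ib_{S\setminus\{s_i\}}=0\,.
\]
The last sum vanishes because it is the image of $\partial\partial e_S$ under the chain map of the minor. Thus $b_S\in Z(\Phi)$.
\end{proof}

\begin{proof}[\textbf{\emph{Proofs of Theorems~\ref{mainthm:minor} and~\ref{mainthm:small}}}]
For Theorem~\ref{mainthm:minor}, let $k=d+1$ and let $H$ be the $k$-graph of $d$-faces of $X$. For each $(d-1)$-face $\rho$ of $X$, the coefficient of $e_\rho$ in $\partial z$ is a functional of $z\in\fC(H)$ that can be anchored at $\rho$, at a cost of $q^{-1}=2t$. These constraints form a closed system $\Phi$ with
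\[
M_k\|\Phi\|=3^{\binom{d+1}2}t^d\cdot2t\,f_{d-1}(X)=C_d\,t^{d+1}f_{d-1}(X)<|H|\,,
\]
and Theorem~\ref{thm:constrained} provides the minor.

For Theorem~\ref{mainthm:small}, put $C=C_dt^{d+1}$, $B=(d+1)(C+2)$ and $\ell=\lfloor B/\theta\rfloor$. Then $d+1\le\ell\le n$ and $\theta(\ell-d)\ge(d+1)(C+1)$. By averaging, some set of $\ell$ vertices spans at least
\[
\theta\binom\ell{d+1}=\frac{\theta(\ell-d)}{d+1}\binom\ell d\ge(C+1)\binom\ell d
\]
faces of dimension $d$. Keep exactly $(C+1)\binom\ell d\le B\ell^d$ of them. The complex that they generate has at most $\binom\ell d$ faces of dimension $d-1$, so Theorem~\ref{mainthm:minor} applies to it.
\end{proof}

\begin{remark}\label{rem:kernel}
Further functionals can be added to $\Phi$, anchored at $\emptyset$, at a cost of $(2t)^{d+1}$ each. For instance, let $F:|X|\to Y$ be a continuous map to any space with $\dim H_d(Y;\F)=\beta<\infty$. If
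\[
f_d(X)>C_d\,t^{d+1}\big(f_{d-1}(X)+(2t)^d\beta\big)\,,
\]
then $X$ has a $K_t^d$-minor all of whose top cycles become null-homologous in $Y$.
\end{remark}

\section{Multiple points of continuous maps}\label{sec:maps}
To derive Theorem~\ref{mainthm:tverberg}, we run the configuration space argument of \v{Z}ivaljevi\'c and Vre\'cica~\cite{ZV} with a chain map in place of an inclusion. The observation that minors suffice for arguments of this kind is Wagner's~\cite{Wagner11}; the details are included for completeness. In this section $r=p^a$ for a prime $p$, the field is $\F_p$, and $G=(\Z/p\Z)^a$.

\subsection{Deleted joins}
The \emph{deleted join} $Y^{*r}_\Delta$ of a complex $Y$ has a vertex $(v,g)$ for each vertex $v$ of $Y$ and each $g\in G$. Its faces are the sets $\bigcup_{g\in G}\sigma_g\times\{g\}$, where the $\sigma_g$ are pairwise disjoint, possibly empty, faces of~$Y$. The group $G$ acts by translating the second coordinate. When $Y$ consists of $s$ isolated points, $Y^{*r}_\Delta$ is the $s\times r$ chessboard complex.

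\begin{fact}[{\cite{ZV,BLVZ}}]\label{fact:chess}
The $(2r-1)\times r$ chessboard complex is $(r-2)$-connected.
\end{fact}

We also need the usual Borsuk--Ulam theorem for $G$ (cf.~\cite{Volovikov}), in a form that applies to chain maps.

\begin{lemma}\label{lem:BU}
Let $W$ be an orthogonal representation of $G$ of dimension $N\ge2$ with no nonzero fixed vector. Let $G$ act simplicially on finite complexes $E$ and $Y$, where $E$ is $(N-1)$-connected. If there is an equivariant chain map $\fC_*(E)\to\fC_*(Y)$ that sends $1$ to $1$, then there is no equivariant continuous map from $|Y|$ to the unit sphere $S(W)$.
\end{lemma}

\begin{proof}
The Borel cohomology $H_G^*(Y;\F_p)$ is the cohomology of $\operatorname{Hom}_G(\mathcal P\otimes\fC_{\ge0}(Y),\F_p)$, where $\mathcal P$ is a free resolution of $\F_p$ over $\F_p[G]$. It is therefore functorial with respect to equivariant chain maps as well as equivariant continuous maps. An equivariant map $|Y|\to S(W)$ would give homomorphisms
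\[
H^N(G;\F_p)\to H^N_G(S(W);\F_p)\to H^N_G(Y;\F_p)\to H^N_G(E;\F_p)\,.
\]
As the chain map preserves the augmentation, their composition is the map induced by sending $E$ to a point. This composition is injective: in the spectral sequence of the Borel fibration of $E$, the differentials into bidegree $(N,0)$ start in rows $1,\dots,N-1$, and these rows vanish.

On the other hand, by the Gysin sequence, the first homomorphism kills the mod $p$ Euler class of $W$. The representation $W$ is a sum of nontrivial characters, real if $p=2$ and complex if $p$ is odd. Its Euler class is thus a product of nonzero linear forms in a polynomial subring of $H^*(G;\F_p)$, and so it is nonzero. This contradicts injectivity.
\end{proof}

\subsection{From minors to multiple points}
It remains to observe that a minor induces an equivariant chain map of deleted joins.

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{mainthm:tverberg}}}]
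By Theorem~\ref{mainthm:minor}, $X$ has a $K_t^d$-minor $(z_S)$ over $\F_p$. Split $[t]$ into $d+1$ parts of size $2r-1$, and let $K\subseteq K_t^d$ consist of the sets that meet each part at most once. Then $E=K^{*r}_\Delta$ is the join of $d+1$ chessboard complexes, and by Fact~\ref{fact:chess} it is $(r(d+1)-2)$-connected. Put $N=(r-1)(m+1)$. The assumption $(r-1)m\le rd$ says precisely that $N-1\le r(d+1)-2$.

Write $G=\{g_1,\dots,g_r\}$, and let $x^g$ denote the copy of a chain $x$ on the vertices with second coordinate $g$. For pairwise disjoint $S_1,\dots,S_r\in K$, define
\[
e_{S_1}^{g_1}\wedge\dots\wedge e_{S_r}^{g_r}\ \longmapsto\ z_{S_1}^{g_1}\wedge\dots\wedge z_{S_r}^{g_r}\,.
\]
The sets $V(z_{S_j})$ are pairwise disjoint, so this is a linear map $\fC_*(E)\to\fC_*(X^{*r}_\Delta)$. It sends $1$ to $1$, and commutes with $\partial$ by the Leibniz rule. Since $e_S$ and $z_S$ have the same degree, reordering the factors produces the same sign on both sides, and hence the map is equivariant.

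Suppose that no $r$ pairwise disjoint faces of $X$ have intersecting images under $F$. A point of $|X^{*r}_\Delta|$ is a formal convex combination $\sum_g\lambda_gx_g$, where the points $x_g$ with $\lambda_g>0$ lie in pairwise disjoint faces of $X$. Send it to
\[
\big(\lambda_g\,,\,\lambda_gF(x_g)\big)_{g\in G}\in(\R^{m+1})^G\,.
\]
This map is continuous and equivariant. It misses the diagonal, since a point sent there would have $\lambda_g=1/r$ for all $g$ and all the $F(x_g)$ equal. Let $W$ be the orthogonal complement of the diagonal, which has dimension $N$ and no nonzero fixed vector. Projecting to $W$ and normalizing yields an equivariant map $|X^{*r}_\Delta|\to S(W)$, contrary to Lemma~\ref{lem:BU}.
\end{proof}

\end{document}
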